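# Cost and output of the LLL algorithm on random lattices of large dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** The LLL algorithm extends Euclid's algorithm to lattices of dimension $d$. We study it on random triangular bases, including the $q$-ary lattices of cryptography. Our estimates are uniform in $d$, and most of them hold for all orders of the swaps at once. We prove that, with overwhelming probability, the number of swaps is comparable to the drop of the potential, so that the classical worst-case bound is attained on average. For $q$-ary lattices we find the order of magnitude of this number. We also prove that the output is exponentially far from optimal. On Goldstein–Mayer lattices with $\log q=\kappa d^2$ and $\kappa$ small, it contains a vector of length at least $e^{\kappa d}q^{1/d}$. For larger moduli, up to $\log q=o(d^3)$, an exponential bound holds for the standard algorithm in most dimensions. The main tool is a count of the inverse branches along which almost all swaps exchange nearly orthogonal vectors.

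## 1. Introduction and statement of results

Let $(b_1,\dots,b_d)$ be a basis of a lattice $\mathcal L\subset\mathbb R^d$, with $d\ge2$. Let $b_i^*$ be the component of $b_i$ orthogonal to $b_1,\dots,b_{i-1}$. We call $\ell_i=\log|b_i^*|$ the *levels* of the basis, $\ell=(\ell_1,\dots,\ell_d)$ its *profile*, and

$$P(\ell)=\frac12\sum_{i<j}(\ell_i-\ell_j)=\sum_{i}\Big(\frac{d+1}2-i\Big)\ell_i \tag{1}$$

its *potential*. The levels add up to $\log\det\mathcal L$, and the aim of lattice reduction is to make the profile flat.

Fix $\delta\in(1/4,1)$. Adding to a basis vector an integer combination of the earlier ones changes no $b_i^*$, and we allow this freely. A *swap* at index $i$ is an exchange of $b_i$ and $b_{i+1}$ which multiplies $|b_i^*|^2$ by a factor less than $\delta$. A *run* is any finite sequence of swaps. It is *complete* if no further swap is possible. The *standard algorithm* of Lenstra, Lenstra and Lovász [18] makes, at each stage, the best swap at the smallest possible index.

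A swap lowers $\ell_i$ and raises $\ell_{i+1}$ by the same amount, which exceeds $g=\frac12\log(1/\delta)$. Write $K$ for the number of swaps in a run and $\Delta$ for the total drop of the potential. The two classical facts about the algorithm are the bound

$$gK\le\Delta, \tag{2}$$

and the inequalities satisfied at the end of a complete run,

$$\ell_i-\ell_{i+1}\le r:=-\tfrac12\log(\delta-\tfrac14). \tag{3}$$

They give a polynomial running time and an approximation factor which is at most exponential in $d$. We ask whether these worst-case bounds reflect the typical behaviour. We first describe the random inputs and what is known about them.

We use three models, and write $\ell^0$ for the initial profile.

* In the *triangular model*, positive integers $c_1,\dots,c_d$ are given and $b_j=c_je_j+\sum_{i<j}x_{ij}e_i$. The $x_{ij}$ are independent and uniform in $\{0,\dots,c_i-1\}$. This contains the Ajtai-type bases of [21].
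* The *real model* is defined in the same way, with real $c_i>0$ and $x_{ij}$ uniform in $[0,c_i)$.
* In the *$q$-ary model*, $q\ge3$, $d=m+n$ with $m,n\ge1$, and the basis consists of the columns of
$$\begin{pmatrix}qI_m&A\\0&I_n\end{pmatrix},\qquad A\text{ uniform in }\{0,\dots,q-1\}^{m\times n}.$$
The case $m=1$ gives the random lattices of Goldstein and Mayer [12].

For $d=2$, a run on the basis $(q,0),(p,1)$ essentially computes the first half of the centered continued fraction of $p/q$. The cost of Euclid's algorithm on random inputs is known very precisely. Hensley [14] and Baladi–Vallée [4] proved that it is asymptotically Gaussian. Baladi–Hachemi [3] obtained a local limit theorem, with a speed of convergence, for diophantine costs. This approach expresses probabilities as sums over inverse branches, through transfer operators. It has been carried over to lattice reduction in the plane [23] and to multidimensional continued fractions in fixed dimension [6]. Extending it to LLL is a central aim of the programme described in [24].

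Much less is known about LLL in large dimension. Daudé–Vallée [9] and Akhavi–Marckert–Rouault [1] treat bases made of independent isotropic vectors, which are already close to being reduced. For the models above, the experiments of Nguyen and Stehlé [21] suggest that the worst-case cost can be attained on average. They also suggest that the approximation factor is exponential, about $1.02^d$ for the first vector.

Madritsch and Vallée [19] studied the cost after replacing the algorithm by a sandpile. Ding, Kim, Takagi, Wang and Yang [10, 11] proved a lower bound of the expected order for a stochastic sandpile, in which the Gram–Schmidt coefficients are resampled at every step. Kim and Venkatesh [16] showed that most reduced bases of a random lattice are close to the worst case, but this does not say which basis the algorithm selects. For the algorithm itself on these inputs, we know of no earlier lower bound of the right order in $d$, either for the cost or for the size of the output.

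From now on, $C$ denotes a positive constant which depends only on $\delta$ and may change from line to line. Our first result reverses (2).

**Theorem 1.1.** *Let $Y\ge0$. In the triangular and $q$-ary models, with probability at least $1-e^{-Y}$, every run satisfies*

$$gK\le\Delta\le C\,(K+d^2\log d+Y).$$

*If $\ell^0$ is nonincreasing and $P(\ell^0)\ge Cd^3$, then with probability at least $1-e^{-d^3}$ every complete run satisfies*

$$P(\ell^0)/C\le K\le C\,P(\ell^0).$$

For $q$-ary lattices we can also treat the case of a smaller potential.

**Theorem 1.2.** *In the $q$-ary model, put $L=\log q$ and*

$$\Pi=\min\{mnL,\ (mL)^{3/2},\ (nL)^{3/2},\ L^3\}.$$

*With probability at least $1-e^{-d^2}$, every complete run satisfies*

$$\Pi/C-Cd^2\log d\le K\le C\,(\Pi+d^2\log d).$$

For instance, $K$ is of order $d^2\log q$ when $m=n$ and $\log q\ge Cd$. For Goldstein–Mayer lattices it is of order $\min\{d\log q,(\log q)^{3/2}\}$, once this quantity exceeds $Cd^2\log d$.

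When $\Pi$ is much smaller than $mnL$, the upper bound says that the algorithm stops long before the profile is flat. This leads to our main result on the output.

**Theorem 1.3.** *Consider the $q$-ary model, and put $L=\log q$.*

(i) *Let $S=mL=\log\det\mathcal L$. Assume $m\le L$ and $d^2\log d\le S^{3/2}$. With probability at least $1-e^{-S^{3/2}}$, every run ends with*

$$\max_i|b_i^*|\ge \exp(\sqrt S/C).$$

(ii) *Let $S=nL$. Assume $n\le L$ and $d^2\log d\le S^{3/2}$. With probability at least $1-e^{-S^{3/2}}$, every run ends with*

$$\min_i|b_i^*|\le q\exp(-\sqrt S/C).$$

(iii) *With probability at least $1-e^{-d^2}$, every run ends with*

$$\sum_i|\ell_i-\ell_i^0|\le C\big(L^2+d\sqrt{L\log d}\big).$$

Take $m=1$ and $\log q=\kappa d^2$ in (i), with $\kappa\le(2C)^{-2}$ fixed and $d$ large. Then, outside an event of probability $\exp(-\kappa^{3/2}d^3)$, *every basis that can be reached by swaps contains a vector of length at least $e^{\kappa d}(\det\mathcal L)^{1/d}$.*

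**Remark 1.4.** *Let $q$ be prime. A given $y\in\mathbb Z^d\setminus q\mathbb Z^d$ lies in $q\mathcal L^*$ with probability at most $q^{-n}$, where $\mathcal L^*$ is the dual lattice. Hence, with probability at least $1-2^{-d}$, all nonzero dual vectors have length at least $(\det\mathcal L)^{-1/d}/6$.*

*By transference [5], $\mathcal L$ then has $d$ independent vectors of length at most $6d(\det\mathcal L)^{1/d}$. So the loss above is really exponential. On the same event $\ell_d\le S/d+2$, with $S$ as in (i). Together with (3) and $\ell_i\ge0$, this gives $\max\ell_i\le C\sqrt S$ for complete runs when $d\ge\sqrt S$. Thus (i) is sharp up to the constant. The exponent $\sqrt{m\log q}$ is the one used heuristically in cryptanalysis [20].*

**Remark 1.5.** *Part (ii) concerns the lattice of a learning-with-errors problem with a secret of dimension $n$. Babai's algorithm [2] recovers an error vector only if its component along each $b_i^*$ is at most $|b_i^*|/2$. In the range of (ii), LLL followed by Babai's algorithm therefore fails, with probability tending to one, for spherical Gaussian noise of standard deviation $q\exp(-\sqrt{n\log q}/2C)$.*

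*Part (iii) concerns small moduli. If $m=n$, $\log d=o(L)$ and $L=o(d)$, then all but $o(d)$ of the levels move by only $o(L)$.*

When $\log q$ is much larger than $d^2$, part (i) says nothing more than the determinant does. In that range we obtain an exponential loss for most dimensions. Let $x_2,x_3,\dots$ be independent and uniform modulo $q$. Let $B_d$ be the output of the standard algorithm on the Goldstein–Mayer basis $qe_1,\ x_2e_1+e_2,\ \dots,\ x_de_1+e_d$.

**Theorem 1.6.** *Let $0<s<1$, let $N$ be large enough in terms of $s$ and $\delta$, and assume $N^2\le\log q\le sN^3$. With probability at least $1-e^{-sN^3/2}$, the basis $B_d$ satisfies*

$$\max_i|b_i^*|>e^{sd}q^{1/d}$$

*for all but at most $CsN$ of the dimensions $d\in[N,2N]$.*

For the first vector alone, we have a weaker bound, in the real model only.

**Proposition 1.7.** *In the real model, let $d=2m$, and let $c_i=e^L$ for $i\le m$ and $c_i=1$ for $i>m$, where $L\ge1$. With probability at least $1-e^{-d}$, every run ends with*

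$$\log|b_1|\ge L-C(L^3/d+\log d).$$

*In particular, if $L=\kappa\sqrt d$ with $\kappa$ small and fixed and $d$ large, then $|b_1|\ge e^{\kappa\sqrt d/4}(\det\mathcal L)^{1/d}$.*

**Remark 1.8.** *We do not prove an exponential lower bound for $|b_1|$, and we obtain no bound on the output when $\log q\ge d^3$. Our constants are effective, but they are far from the value $1.02$ seen in experiments.*

The proofs compare two exponents. An inverse branch along which the potential drops by $X$ has weight $e^{-2X}$, as in the transfer operator of the Gauss map. Section 2 shows that only about $e^{3X/2}$ branches consist almost entirely of swaps of nearly orthogonal vectors. Section 3 deduces that every run on a typical input contains many of the other, *oblique*, swaps. It also shows that oblique swaps use up a limited supply of convexity in the profile. The theorems are derived in Section 4, and the Appendix lists variants of the algorithm to which they apply.

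Several ingredients have precedents. Encoding an execution to obtain an average-case lower bound is a familiar device for sorting algorithms [15]. Recording only what crosses a few cuts goes back to Hennie [13]. Integration over the flags of a random lattice is the method of [16]. The fact that a swap averages two levels, and so decreases convex functions of the profile, is studied in [7]. The main new ingredient is Proposition 2.1.

## 2. Counting inverse branches

We begin with notation. The *flag* of a basis is the chain of sublattices $F_i=\mathbb Zb_1+\dots+\mathbb Zb_i$, for $0\le i\le d$. It determines each $b_i^*$ up to sign. We fix the signs by making the first nonzero coordinate positive. For $p<p'$, we identify $F_{p'}/F_p$ with its orthogonal projection on the span of $b_{p+1}^*,\dots,b_{p'}^*$.

An exchange at index $i$ changes only $F_i$. The plane lattice $F_{i+1}/F_{i-1}$ has a basis $(u,v)$ such that $F_i/F_{i-1}$ is $\mathbb Zu$ before the exchange and $\mathbb Zv$ after it. Let $t=\log(|u|/|v|)$ be the *drop*, and let $\theta$ be the angle between $u$ and $v$. Up to sign, the Gram–Schmidt vectors at positions $i$ and $i+1$ are

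$$u,\ \ u'=v-\mu u\quad\text{before},\qquad\qquad v,\ \ v'=u-\nu v\quad\text{after}, \tag{4}$$

where $\mu=e^{-t}\cos\theta$ and $\nu=e^{t}\cos\theta$.

Choose the signs of $u$ and $v$ so that $v$ and $v'$ obey our sign convention. The new flag determines $v$, $v'$ and the class of $\nu$ modulo $1$. So the old flag is determined by the new flag, the index $i$, and the integer $\lfloor\nu\rfloor$, which we call the *digit*. For $t\ge0$ we have

$$1+|\lfloor\nu\rfloor|\le3e^t. \tag{5}$$

**Definition.** *An exchange is a $\gamma$-step if $t\ge\gamma$. It is $\varepsilon$-oblique if $|\cos\theta|\ge\varepsilon$.*

This section is devoted to the following bound.

**Proposition 2.1.** *For every $\gamma>0$ there are $\varepsilon_0\in(0,1)$ and $\Lambda\ge1$ with the following property. Let $F$ be a flag of a lattice of any dimension $d$, and let $X,R\ge0$. Consider the sequences of $\gamma$-steps which end at $F$, have total drop at most $X$, and contain at most $R$ steps that are $\varepsilon_0$-oblique. The number of flags at which such a sequence can start is at most*

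$$\exp\big(\tfrac32X+\Lambda(R+d)\big).$$

Recording the index of every step would cost a fixed factor per step. This is too much when $\gamma$ is small. We shall instead use that an exchange with small $\nu$ nearly permutes the Gram–Schmidt vectors. The next lemma shows that an approximate list of these vectors is enough to recover the flag.

Let $\mathcal M$ be a lattice of rank $k$, with a flag whose Gram–Schmidt vectors are $f_1,\dots,f_k$. Let $\|z\|_f$ be the sum of the absolute values of the coordinates of $z$ in the basis $(f_i)$. A list $(a_1,\dots,a_k)$ of vectors in the span of $\mathcal M$ is a *frame of error $\eta$*, with *labelling* $\pi\in\mathfrak S_k$, if for suitable signs

$$\|a_{\pi(i)}\pm f_i\|_f\le\eta\qquad(1\le i\le k).$$

**Lemma 2.2.** *Suppose that we know $\mathcal M$ and a frame of error at most $1/10$, but not the flag. Then:*

(a) *$\pi(1)$ determines $\pm f_1$;*

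(b) *$\pi(k)$ determines the member of rank $k-1$ of the flag, and hence $\pm f_k$;*

(c) *$\pi$ determines the whole flag.*

**Proof.** In the $\ell^1$ operator norm, the matrix of $(a_j)$ in the basis $(f_i)$ is within $1/10$ of a signed permutation matrix. So $(a_j)$ is a basis, and the corresponding norm satisfies

$$\tfrac9{10}\|z\|_a\le\|z\|_f\le\tfrac{11}{10}\|z\|_a .$$

(a) The last nonzero $f$-coordinate of a nonzero $z\in\mathcal M$ is an integer. Therefore $\|z\|_a\ge10/11$. One of the lattice vectors $\pm f_1$ is within $1/9$ of $a_{\pi(1)}$ for $\|\cdot\|_a$. It is the only lattice vector with this property.

(b) Let $\varphi$ be a nonzero linear form which is integer-valued on $\mathcal M$. At the first $f_i$ on which it does not vanish, it takes an integer value. Since $\|f_i\|_a\le10/9$, we get $\max_j|\varphi(a_j)|\ge9/10$.

The $k$-th $f$-coordinate is such a form. After a change of sign, its values are within $1/10$ of $1$ at $a_{\pi(k)}$, and within $1/10$ of $0$ at the other $a_j$. By the previous inequality, no other integer-valued form has this property. Its kernel is the required sublattice.

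(c) Find $f_1$ by (a). Discard $a_{\pi(1)}$, and project $\mathcal M$ and the other $a_j$ orthogonally to $f_1$. The projection deletes one coordinate, so it does not increase the error. Now use induction on $k$. $\square$

**Proof of Proposition 2.1.** Let $w\ge2$ be a large integer, to be chosen in terms of $\gamma$, and put $\varepsilon_0=e^{-w^2}/(100w^2)$. Consider a sequence as in the statement. It has $K\le X/\gamma$ steps, with indices $i_1,\dots,i_K$. We attach to it a code from which its initial flag can be recovered when $F$ is known.

*Ordering the steps.* Two consecutive steps whose indices differ by at least $2$ can be performed in either order. This changes neither their drops, nor their angles, nor the resulting flag. Taking the lexicographically smallest rearrangement, we may assume that $i_{j+1}\ge i_j-1$ for all $j$. Then

$$\sum_j|i_{j+1}-i_j|\le2K+d. \tag{6}$$

*Cuts and marks.* Choose a residue class modulo $w$ which contains the indices of at most $K/w$ steps. The *cuts* are $0$, $d$, and the elements of this class between them. Two consecutive cuts $p<p'$ bound a *strip*, whose lattice $F_{p'}/F_p$ has rank at most $w$.

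A step whose index is a cut is a *crossing*. Any other step is *internal* to one strip. It changes the flag of that strip, but not its lattice. We mark:

* all crossings;
* the internal steps which are $\varepsilon_0$-oblique or have drop larger than $w^2$;
* every $w^2$-th internal step of each strip.

The numbers $M_1$ of crossings and $M_2$ of marked internal steps satisfy

$$M_1\le\frac X{\gamma w},\qquad M_2\le R+\Big(1+\frac1\gamma\Big)\frac X{w^2}. \tag{7}$$

*Decoding.* We go through the sequence backwards. At every moment we keep the sublattices $F_p$ at the cuts. We also keep, for each strip, a list of vectors which is a frame of error at most $1/10$ for its current flag. At the start these lists are the Gram–Schmidt vectors of $F$. There are three kinds of steps.

At an unmarked step we do nothing, so we need not know that it occurs. For such a step $|\mu|\le|\nu|\le1/(100w^2)$. By (4),

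$$v=u'+\mu u,\qquad v'=(1-\mu\nu)u-\nu u'.$$

The change of Gram–Schmidt coordinates is thus within $1/(50w^2)$ of a signed permutation, in the $\ell^1$ operator norm. The list remains a frame, with a new labelling. If its error was $\eta$, the quantity $1+\eta$ is multiplied by at most $1+1/(50w^2)$.

At a marked internal step, the code gives the index, the digit, and the labelling of the frame of that strip. By Lemma 2.2(c) we recover the flag of the strip. We undo the step, and replace the list by the exact Gram–Schmidt vectors. The error is now zero.

At a crossing, the code gives the index $p$, the digit, and two labels. These are the label of the last vector in the strip to the left of $p$, and that of the first vector in the strip to the right. By Lemma 2.2(a),(b) we recover $F_{p-1}$, $F_{p+1}$, and the vectors $v,v'$ of (4). The digit then gives the previous $F_p$ and the vectors $u,u'$.

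We then update the two lists. In the left list, we replace the labelled vector by $u$ and project the others orthogonally to $v$. In the right list, we replace the labelled vector by $u'$ and project the others orthogonally to $v'$. The crossing changes no other Gram–Schmidt vector, and each projection deletes one coordinate. So the errors do not increase.

A strip undergoes fewer than $w^2$ unmarked steps before its error is reset to zero. The errors therefore never exceed $e^{1/50}-1<1/10$. At the end, the code gives the labelling of every strip, and Lemma 2.2(c) yields the initial flag.

*Counting the codes.* Fix the residue class and the numbers $M_1,M_2$, and put $M=M_1+M_2$.

The indices of the marked steps form a subsequence of $(i_j)$, so their total variation also obeys (6). Since $\sum_{j\in\mathbb Z}e^{-|j|/w}\le3w$, the number of such sequences is at most

$$d\,(3w)^M\exp\big((2X/\gamma+d)/w\big).$$

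By (5), the digits $n_1,\dots,n_M$ satisfy $\prod(1+|n_j|)\le3^Me^X$. Since $\sum_{n\in\mathbb Z}(1+|n|)^{-5/4}<9$, the number of digit sequences is at most

$$9^M(3^Me^X)^{5/4}\le36^Me^{5X/4}.$$

There are at most $w^{2M_1}w^{wM_2}w^d$ choices for the labels and labellings.

Now sum over the $w$ residue classes, and sum the geometric series in $M_1$ and $M_2$ over the range (7). The logarithm of the number of codes is at most

$$\frac54X+\frac{X}{\gamma w}\big(2+\log(108w^3)\big)+\Big(R+\Big(1+\frac1\gamma\Big)\frac X{w^2}\Big)\log(108w^{w+1})+O_w(d).$$

The coefficient of $X$ tends to $5/4$ as $w\to\infty$. We choose $w$ so that it is at most $3/2$. $\square$

## 3. Bounds on the number of oblique swaps

Let $\varepsilon_0$ and $\Lambda$ be given by Proposition 2.1 for $\gamma=g/2$, and put $\varepsilon=\varepsilon_0/2$. From now on, $R$ is the number of $\varepsilon$-oblique swaps in a run. We first bound $R$ from below for random inputs, and then from above for all inputs.

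Theorem 1.6 requires a slightly larger class of inputs. Let $1\le m\le d$. Fix a basis $b_1,\dots,b_m$ of a sublattice of $\mathbb Z^m$, and positive integers $c_{m+1},\dots,c_d$. For $j>m$ put $b_j=x_j+c_je_j$, where $x_j$ is uniform in $\mathbb Z^{j-1}$ modulo the lattice generated by $b_1,\dots,b_{j-1}$. We call this an *integer model*. Its profile $\ell^0$ is deterministic, and its initial flag is uniformly distributed on a set of cardinality

$$\prod_{j>m}\ \prod_{i<j}e^{\ell_i^0}. \tag{8}$$

For an integer model we set

$$E=d^2\log d+\sum_{i<j\le m}\max(\ell_i^0-\ell_j^0,0).$$

The triangular and $q$-ary models are integer models with $E=d^2\log d$. For the real model we set $E=d\log d$.

**Proposition 3.1.** *Consider an integer model or the real model, and let $Y\ge0$. With probability at least $1-e^{-Y}$, every run satisfies*

$$\Delta\le C\,(R+E+Y).$$

The proof uses the invariant measure on flags. Let $G=\mathrm{GL}_d(\mathbb R)$, and let $U$ be the group of upper triangular unipotent matrices. Write $B\in G$ as $k\,\mathrm{diag}(e^{\ell})\,z$, with $k\in \mathrm O(d)$ and $z\in U$. Then $\ell$ is the profile of the columns of $B$. The measure

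$$e^{2P(\ell)}\,dk\,d\ell\,dz \tag{9}$$

is a two-sided Haar measure on $G$ (see [17, Ch. VIII]). We normalise it so that $\mathrm O(d)$ and $U/U(\mathbb Z)$ have mass one. Let $\mathrm{vol}$ be the induced measure on $\mathcal Y=G/U(\mathbb Z)$.

A point of $\mathcal Y$ defines a lattice with a flag, and each such pair comes from exactly $2^d$ points. For a measurable relation $\mathcal R$ between flags of the same lattice, we have

$$\int_{\mathcal Y}\#\{F:(F',F)\in\mathcal R\}\,d\mathrm{vol}(F')=\int_{\mathcal Y}\#\{F':(F',F)\in\mathcal R\}\,d\mathrm{vol}(F). \tag{10}$$

Indeed, both sides unfold to $2^d$ times the integral over $G/\mathrm{GL}_d(\mathbb Z)$ of the number of related pairs.

For $Z\ge1$, let $\Omega(Z)\subset\mathcal Y$ be the set of flags with the following two properties:

* each level is within $1/d$ of the corresponding $\ell_i^0$;
* the flag starts a sequence of $(g/2)$-steps, of some total drop $X\ge Z$, in which at most $X/(8\Lambda)$ steps are $\varepsilon_0$-oblique.

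**Lemma 3.2.** *We have $\mathrm{vol}\,\Omega(Z)\le\exp\big(2P(\ell^0)-Z/4+Cd\log d\big)$.*

**Proof.** For an integer $j\ge Z$, let $\mathcal R_j$ relate the two ends of each such sequence with $j-1<X\le j$. The final flag has levels within $j+1$ of those of $\ell^0$, and satisfies $2P\le2P(\ell^0)+d-2(j-1)$. By (9), these final flags lie in a set of volume at most

$$(2j+2)^d\exp\big(2P(\ell^0)+d+2-2j\big).$$

By Proposition 2.1, each of them is related to at most $\exp(13j/8+\Lambda d)$ initial flags. Apply (10), use $(2j+2)^de^{-j/8}\le(Cd)^d$, and sum the remaining factor $e^{-j/4}$ over $j\ge Z$. $\square$

**Proof of Proposition 3.1.** Call an input *bad* if it has a run with

$$\Delta\ge8\Lambda R+Z+d .$$

It suffices to show that the probability of a bad input is at most $\exp(CE-Z/4)$, and then to take $Z=4(CE+Y)$.

*Thickening the input.* Let $\eta>0$ be a small constant depending on $\delta$. Let $\mathcal H$ be the set of upper triangular matrices whose entries differ from those of the identity by at most $\eta d^{-2}$. Then $\|h-1\|\le\eta/d$ for $h\in\mathcal H$.

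Apply $kh$, with $k\in\mathrm O(d)$ and $h\in\mathcal H$, to all the flags of a run. Lengths in every quotient lattice are multiplied by factors $\exp(O(\eta/d))$. So each level, each drop and each $\cos\theta$ changes by $O(\eta/d)$. The total drop is a difference of two potentials, and changes by $O(\eta d)$.

For small $\eta$, the swaps thus become $(g/2)$-steps. At most $R$ of them are $\varepsilon_0$-oblique, and their total drop is at least $\Delta-d$. Hence

$$B\text{ bad}\quad\Longrightarrow\quad\text{the image of }\mathrm O(d)\,\mathcal H\,B\text{ in }\mathcal Y\text{ lies in }\Omega(Z). \tag{11}$$

*The real model.* Here $B=\mathrm{diag}(e^{\ell^0})\,z$, with $z$ uniform in $U/U(\mathbb Z)$. Using only the diagonal elements of $\mathcal H$ in (11), we get from (9)

$$\mathrm{vol}\,\Omega(Z)\ge\mathbb P(\text{bad})\,\exp\big(2P(\ell^0)-Cd\log d\big).$$

Lemma 3.2 gives the required bound.

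*The integer models.* Choose one basis $B$ for each possible initial flag. After a fixed orthogonal change of coordinates in $\mathbb R^m$, all these bases are upper triangular with diagonal $e^{\ell^0}$. For $j\ge m$, we still write $\mathbb Z^j$ for the image of that lattice.

By right invariance, each set $\mathrm O(d)\mathcal HB$ has the same Haar measure as $\mathrm O(d)\mathcal H$. By (9) this is at least $\exp(-Cd^2\log d)$. We must bound the multiplicity with which these sets cover $\mathcal Y$.

Fix $(k,h,B)$, and suppose that $k'h'B'\in khB\,U(\mathbb Z)$. Then $k'=k$. The matrix $z=h'^{-1}h$ is unipotent upper triangular, satisfies $\|z-1\|\le1/2$, and maps the flag of $B$ to that of $B'$. Since $z$ determines $h'$ and $B'$, it suffices to count the possible $z$.

Let $B_0$ be the upper left $m\times m$ block of $B$, which is the same for $B'$. The corresponding block of $z$ is $B_0\xi B_0^{-1}$, for some unipotent upper triangular integer matrix $\xi$. Its $(i,j)$ entry equals $e^{\ell_i^0-\ell_j^0}\xi_{ij}$ plus a function of entries of $\xi$ closer to the diagonal. This entry lies in $[-1/2,1/2]$. Once the entries closer to the diagonal are chosen, there are thus at most $1+e^{\ell_j^0-\ell_i^0}$ choices for $\xi_{ij}$.

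Now let $j>m$, and suppose that the first $j-1$ columns of $z$ are known. The vector

$$zb_j-c_je_j=zx_j+c_j(ze_j-e_j)$$

belongs to $\mathbb Z^{j-1}$, and is within $c_j/2$ of the known vector $zx_j$. This leaves at most $(c_j+1)^{j-1}\le(2c_j)^{j-1}$ choices for the $j$-th column.

The multiplicity is therefore at most

$$\prod_{i<j\le m}\big(1+e^{\ell_j^0-\ell_i^0}\big)\ \prod_{j>m}\prod_{i<j}2e^{\ell_j^0}.$$

By (11), the number of bad inputs is at most this multiplicity times $\exp(Cd^2\log d)\,\mathrm{vol}\,\Omega(Z)$. Divide by (8) and apply Lemma 3.2, recalling that $e^{2P(\ell^0)}=\prod_{i<j}e^{\ell_i^0-\ell_j^0}$. The exponentials with $j>m$ cancel, and we obtain

$$\mathbb P(\text{bad})\le e^{Cd^2\log d-Z/4}\prod_{i<j\le m}\big(1+e^{\ell_i^0-\ell_j^0}\big)\le e^{CE-Z/4}.\qquad\square$$

We turn to upper bounds for $R$, which involve no randomness. Put $\omega=-\log\sin\theta\ge0$. By (4), a swap acts on $(\ell_i,\ell_{i+1})$ as

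$$(y+t+\omega,\ y)\longmapsto(y+\omega,\ y+t), \tag{12}$$

where $y$ is the old value of $\ell_{i+1}$. Here $t\ge g$, and $\omega\ge\varepsilon^2/2$ if the swap is $\varepsilon$-oblique.

The new pair is a convex combination of the old pair and its transpose. So the profile stays in the convex hull of the permutations of $\ell^0$. For a convex function $\psi$ with Lipschitz derivative, the swap decreases $\sum_j\psi(\ell_j)$ by

$$\int_0^t\!\!\int_0^\omega\psi''(y+\alpha+\beta)\,d\alpha\,d\beta. \tag{13}$$

For any constant $\ell_*$, the *reflection* $\ell_j\mapsto\ell_*-\ell_{d+1-j}$ preserves the potential and the form of (12), with the same $t$ and $\omega$.

**Lemma 3.3.** (a) *Suppose that the initial levels are all at least $\ell_*$, or all at most $\ell_*$, and that $S=\sum_i|\ell_i^0-\ell_*|\ge1$. Then every run has $R\le CS^{3/2}$.*

(b) *Suppose that $\ell_i^0=L$ for $i\le m$ and $\ell_i^0=0$ for $i>m$. Then every run satisfies*

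$$\Delta=\sum_i|i-m-\tfrac12|\,|\ell_i-\ell_i^0|,\qquad\sum_i|\ell_i-\ell_i^0|\le2\sqrt{L\Delta},\qquad R\le CL^{3/2}\Delta^{1/2}.$$

**Proof.** (a) By translation and reflection, we may assume that all levels are nonnegative and add up to $S$. Put $H=\sqrt S$. We count separately the swaps with $y\le H$ and those with $y>H$.

Take $\psi$ with $\psi(0)=\psi'(0)=0$, and with $\psi''$ equal to the indicator function of $[0,H+2]$. Then $0\le\sum\psi(\ell_j)\le(H+2)S$. Since $g<1$, formula (13) shows that an oblique swap with $y\le H$ decreases this sum by at least $g\varepsilon^2/2$. No swap increases it. So there are at most $CS^{3/2}$ such swaps.

For the others, consider

$$Q=\sum_{j<j'}\min(\ell_j,H)\,\ell_{j'}\in[0,S^2].$$

A swap at $i$ preserves $\ell_i+\ell_{i+1}$. By concavity, it does not decrease $\min(\ell_i,H)+\min(\ell_{i+1},H)$. So the sum of the terms with $(j,j')\ne(i,i+1)$ does not decrease.

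The remaining term passes from $\min(y+t+\omega,H)\,y$ to $\min(y+\omega,H)\,(y+t)$. If $y+\omega\ge H$, it increases by $Ht$. Otherwise it does not decrease, because $(y+\omega)(y+t)\ge(y+t+\omega)y$.

Thus $Q$ never decreases, and each swap with $y>H$ increases it by at least $Hg$. There are at most $S^2/(Hg)=S^{3/2}/g$ such swaps.

(b) All levels stay in $[0,L]$, so $\ell_i-\ell_i^0$ is nonpositive for $i\le m$ and nonnegative for $i>m$. These differences add up to zero, and the formula for $\Delta$ follows from (1).

Next, for numbers $z_i\in[0,h]$ we have

$$\sum_{i\ge1}(i-\tfrac12)z_i\ge\frac1{2h}\Big(\sum_iz_i\Big)^2. \tag{14}$$

Indeed, the left side is the first moment of a step function bounded by $h$ on $[0,\infty)$. For a given integral, this moment is smallest when the function equals $h$ on an initial interval.

Let $M=\frac12\sum|\ell_i-\ell_i^0|$, which is the total change on either side of $m+\frac12$. Applying (14) to both sides gives $\Delta\ge M^2/L$. This is the second claim.

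Finally, $\sum\ell_i(L-\ell_i)$ vanishes initially and is at most $2LM$ at the end. By (13), each swap increases it by $2t\omega\ge0$, which is at least $g\varepsilon^2$ for an oblique swap. Hence $R\le CLM\le CL^{3/2}\Delta^{1/2}$. $\square$

## 4. Proofs of the theorems

### 4.1. The number of swaps

**Proof of Theorem 1.1.** The first assertion follows from (2), Proposition 3.1 and $R\le K$.

Suppose that $\ell^0$ is nonincreasing. The linear function $P$ is at least $-P(\ell^0)$ at every permutation of $\ell^0$, and hence on their convex hull. By (3), a complete run ends with $P\le rd^3/12$. So

$$P(\ell^0)-rd^3/12\le\Delta\le2P(\ell^0). \tag{15}$$

The second assertion follows from the first with $Y=d^3$. $\square$

**Proof of Theorem 1.2.** On the event of Proposition 3.1, every run has $\Delta\le C(R+E+Y)$. Lemma 3.3(a), with $\ell_*=0$ and with $\ell_*=L$, gives

$$R\le C\min\{(mL)^{3/2},(nL)^{3/2}\}.$$

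Lemma 3.3(b) gives $\Delta\le C(L^{3/2}\Delta^{1/2}+E+Y)$, and therefore

$$\Delta\le C\,(L^3+E+Y). \tag{16}$$

Also $\Delta\le2P(\ell^0)=mnL$, by the upper bound in (15), which holds for all runs. Thus, with probability at least $1-e^{-Y}$, every run satisfies

$$\Delta\le C\,(\Pi+d^2\log d+Y). \tag{17}$$

With $Y=d^2$ and (2), this is the upper bound on $K$.

For the lower bound, Theorem 1.1 reduces us to proving that $\Delta\ge\Pi/C$ for complete runs. The argument only involves profiles, so by reflection we may assume $m\le n$. Put $\rho=3/(8r)$. If $\rho L<1$, then $\Pi$ is bounded and the theorem's lower bound is trivial. Otherwise, set

$$a=\min(m,\lfloor\rho L\rfloor),\qquad b=\min\big(n,\lfloor\sqrt{\rho aL}\rfloor\big),$$

so that $1\le a\le b$.

Let $u_i\ge0$ be the total drop of the swaps at index $i$, with $u_0=u_d=0$. Then $\sum u_i=\Delta$ and $u_i-u_{i-1}=\ell_i^0-\ell_i$. By (3),

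$$2u_i-u_{i-1}-u_{i+1}\ge L\,\mathbf 1_{\{i=m\}}-r .$$

Multiply this by $\phi_i=\frac12\max\{0,(i-m+a)(m+b-i)\}$ and sum by parts. Since $2\phi_i-\phi_{i-1}-\phi_{i+1}\le1$, we obtain

$$\Delta\ge L\phi_m-r\sum_i\phi_i\ge\frac{Lab}2-\frac{r(a+b)^3}{12}\ge\frac{Lab}2-\frac{2rb^3}3\ge\frac{Lab}4 .$$

If $L\le m$, then $Lab\ge L^3/C$. If $L>m$, then $Lab\ge mL\min(n,\sqrt{mL})/C$. In both cases $Lab\ge\Pi/C$. $\square$

### 4.2. The output for moderate moduli

**Proof of Theorem 1.3.** For (i), take $Y=S^{3/2}$ in (17). This gives $\Delta\le CS^{3/2}$. The hypothesis $m\le L$ means that $m\le\sqrt S$. By (1),

$$\sum_i(i-\tfrac12)\ell_i=\Delta+\tfrac12m^2L\le CS^{3/2}.$$

The levels are nonnegative and add up to $S$. By (14), the left side is at least $S^2/(2\max\ell_i)$. Hence $\max\ell_i\ge\sqrt S/C$.

For (ii), apply the same computation to the reflected profile $(L-\ell_{d+1-i})_i$, which exchanges the roles of $m$ and $n$.

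Part (iii) follows from (16) with $Y=d^2$ and the second inequality of Lemma 3.3(b). $\square$

**Proof of Proposition 1.7.** The derivation of (16) also applies to the real model, where $E=d\log d$. Take $Y=d$. The formula for $\Delta$ in Lemma 3.3(b) then gives

$$(m-\tfrac12)(L-\ell_1)\le\Delta\le C(L^3+d\log d).$$

Since $b_1=b_1^*$, this is the first claim. The second follows because $(\det\mathcal L)^{1/d}=e^{L/2}$. $\square$

### 4.3. The output for large moduli

**Proof of Theorem 1.6.** Put $L=\log q$. Call a dimension $k\in[N,2N]$ *flat* if all the levels of $B_k$ are at most $L/k+sk$. We show that two flat dimensions are either very close together or far apart.

If $k$ is flat, the differences between $L/k+sk$ and the levels of $B_k$ are nonnegative and add up to $sk^2$. Therefore

$$\sum_{i<j\le k}|\ell_i-\ell_j|\le sk^3\le8sN^3, \tag{18}$$

and the potential of $B_k$ has absolute value at most $4sN^3$.

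Fix $k<k'=k+n$ in $[N,2N]$, and write $nL=\tau N^3$. The standard algorithm reduces the first $k$ vectors before it uses the others. So it obtains $B_{k'}$ by a run which starts from $B_k$ followed by $n$ unused input vectors.

Condition on $x_2,\dots,x_k$, and suppose that $k$ is flat. This starting basis then follows an integer model with $m=k$. By (18), it has $E\le9sN^3$ for large $N$. All its levels are at most $\ell_*=L/k+sk$, and their differences from $\ell_*$ add up to

$$k'\ell_*-L=\frac{nL}k+skk'\le(\tau+4s)N^2 .$$

Apply Proposition 3.1 with $Y=sN^3$, together with Lemma 3.3(a). Outside an event of probability $e^{-sN^3}$, we get

$$\Delta\le C_1\big((\tau+4s)^{3/2}+s\big)N^3, \tag{19}$$

where $C_1\ge1$ depends only on $\delta$.

On the other hand, the potential of the starting basis is that of $B_k$ plus $nL/2$. If $k'$ is also flat, it follows that

$$\Delta\ge(\tau/2-8s)N^3. \tag{20}$$

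Choose $\tau_0\in(0,1)$ such that $C_1(5\tau)^{3/2}\le\tau/4$ for all $\tau\le\tau_0$. If $s\le\tau\le\tau_0$, then (19) and (20) force $\tau\le C_2s$, where $C_2=4(C_1+8)$. This conclusion is trivial if $\tau<s$.

There are at most $(N+1)^2$ pairs $(k,k')$. So, with probability at least $1-e^{-sN^3/2}$, any two flat dimensions at distance at most $n_0=\tau_0N^3/L$ are at distance at most $n_1=C_2sN^3/L$.

The hypothesis $N^2\le L\le sN^3$ gives $n_0\le N$ and $n_1\ge1$. Cover $[N,2N]$ by at most $2N/n_0$ intervals of length $n_0$. Each of them contains at most $n_1+1\le2n_1$ flat dimensions. The total number of flat dimensions is thus at most $4C_2sN/\tau_0$. $\square$

## Appendix. Variants of the algorithm

The proofs use two properties of the algorithm. The first is that every exchange is between adjacent vectors and has drop at least a fixed $g>0$. The second, needed only for statements about complete runs, is that the output satisfies (3) for some fixed $r$. Theorem 1.6 also uses that the first $k$ vectors are reduced before the others are touched.

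In Siegel's variant, which is the one used in [10, 16], one size-reduces and then swaps when $|b_{i+1}^*|^2<\delta'|b_i^*|^2$, for a fixed $\delta'<3/4$. Such an exchange is a swap in our sense with $\delta=\delta'+1/4$, and the output satisfies (3).

The floating-point algorithm of [22] makes only exchanges which are swaps for a slightly larger value of $\delta$. Its output satisfies (3) with a slightly larger value of $r$.

Parallel versions, such as the one in [25], make simultaneous swaps at indices that are not adjacent. These can be listed one after the other to form a run.

Theorems 1.1–1.3 and Proposition 1.7 therefore hold for all these variants. They do not cover deep insertions or block reduction [8], whose steps may increase the potential.
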